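# Selmer groups along special curves on the non-ordinary eigencurve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the locus where the Selmer rank jumps in the two-variable family of cyclotomic twists of a non-ordinary component of the eigencurve. We prove that it contains no translate of a formal subtorus through a critical point, unless the subtorus is parallel to the central line. No hypothesis on the residual representation is needed. We apply this at the boundary of weight space, to newforms of level $Np^n$ and positive slope $O(p^{-n})$. Their twists by characters of conductor $O(p^n)$ have trivial central Selmer group once the nebentypus of the twist is sufficiently ramified. Under a residual hypothesis, the central $L$-values are nonzero as well.

**Contents.** 1. Introduction. 2. Notations and structure. 3. Local conditions. 4. Selmer complexes on the eigencurve. 5. Curves of constant Sen weights. 6. Special curves. 7. An application to highly ramified newforms.

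## 1. Introduction

In a $p$-adic family of Galois representations, the Selmer rank has a generic value and is larger on a jump locus. Bellaïche [Be1] and Pottharst [Po] studied this for trianguline families in characteristic zero. Jain [Ja] showed that the jump locus is Zariski closed in pseudorigid families, so also at the boundary of weight space. These results do not say where the locus is. For modular forms, one expects it to contain few arithmetic points beyond those supplied by the sign of the functional equation.

There are two variables, the weight $\kappa$ of the form and the twisting character $\chi$. When only $\chi$ moves, the expectation is a theorem of Rohrlich [Ro] and Kato [Ka]. On the central line $\chi^2=\kappa$ of a Hida family, it is a conjecture of Greenberg [Gr]; see [Vi] for recent work. When both variables move, infinitely many central points can lie on a curve $\chi=\chi_0\kappa^s$ for any $s\in\mathbb Q_p$. We show that in positive slope the only direction that can occur in the jump locus is $s=1/2$.

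Let $p$ be odd. Let $X$ be the normalization of the non-ordinary part of the cuspidal eigencurve of tame level $N$, lying over weight space $\mathscr W$. For $x\in X$, let $h(x,\chi)$ be the dimension of the first cohomology of the trianguline Selmer complex of $V_x\otimes\chi$. It is defined for $x$ outside a discrete set (Definition 4.3).

Fix a weight $\kappa_0$ and a Galois character $\chi_0$, of integer weights $k_0$ and $m_0$ with $1\le m_0\le k_0-1$. Fix $a,b\in\mathbb Z_p$, not both divisible by $p$, with $a\ne0$. Let $\mathscr T$ be the disc of characters of $1+p\mathbb Z_p$, and for $\tau\in\mathscr T$ put
$$\kappa=\kappa_0\tau^a,\qquad \chi=\chi_0\tau^b .$$
A *special curve* of *direction* $s=b/a$ is a connected component of $X\times_{\mathscr W}\mathscr T$.

**Theorem 1.1.** *On a special curve of direction $s\neq 1/2$, we have $h(x,\chi)=0$ outside a discrete subset.*

The closest earlier work is that of Pollack and Serban [PS] on Hida families. They use a $p$-adic Manin–Mumford theorem to show that infinitely many unforced zeros of $L$-values must line up along curves of this kind. They then exclude such curves by computation in examples. Theorem 1.1 excludes the non-central ones for the Selmer groups of every family of positive slope.

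For rational $s\in[0,1]$, the curve passes through non-central critical points, and the theorem follows from Kato's work. The difficulty lies in all the other directions. If $s$ is irrational and $m_0=k_0/2$, every critical point of the curve is central, so no $L$-value on it is known in advance to be nonzero.

We use instead the points where $\chi$ has a positive integer weight but $\kappa$ does not. There, the trianguline local condition can be described without the triangulation. It therefore extends over the Zariski closure, in the space of Galois representations, of the infinitely many eigenforms of that weight. This lets us transfer the nonvanishing of a Selmer group from a classical form to its other refinement.

Several ingredients are borrowed. The two refinements are the crossing branches of the infinite fern of Gouvêa and Mazur [GM]. Passing between them near the boundary of weight space is a device of Newton and Thorne [NT2]. The boundedness statement that makes the Zariski closure useful follows an argument of Pan [Pa].

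Combined with Selmer complexes over pseudorigid spaces, Theorem 1.1 gives the following result on classical forms.

**Theorem 1.2.** *Fix an odd prime $p$, a level $N$ prime to $p$, an even weight $k\ge2$, and integers $M,c\ge0$. There is an integer $n_0$ with the following property. Let $f$ be a newform of weight $k$ and level $Np^n$, whose nebentypus has conductor divisible by $p^n$, and suppose that*
$$0<v(a_p(f))\le M/p^n .$$
*Let $\xi$ be a Dirichlet character of conductor dividing $Np^{n+c}$. If the nebentypus of $f\otimes\xi$ has conductor divisible by $p^{n_0}$, then*
$$H^1_f\big(\mathbb Q,V_{f\otimes\xi}(k/2)\big)=0 .$$
*In particular, for $k=2$ the abelian variety attached to $f\otimes\xi$ has finitely many rational points.*

**Theorem 1.3.** *Suppose that $p\ge5$. In Theorem 1.2 we can choose $n_0$ so that also $L(f\otimes\xi,k/2)\ne0$, whenever the residual representation $\bar\rho$ of $f$ satisfies these conditions:*

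1. *its restriction to $G_{\mathbb Q(\mu_p)}$ is absolutely irreducible;*
2. *its restriction to $G_{\mathbb Q_p}$ has only scalar endomorphisms, and is not a twist of an extension of $\bar\varepsilon^{\,i}$ by $1$ with $i\in\{0,\pm1\}$, where $\bar\varepsilon$ is the mod $p$ cyclotomic character.*

**Remark 1.4.** These results fall short of the full finiteness expectation in three ways. We do not treat ordinary components. We do not decide which curves of direction $1/2$ lie in the jump locus; this is the direction in which the root number can force vanishing. Finally, $n_0$ depends on $M$ and $c$.

The proof has a simple geometric picture. Over a small disc near the boundary of weight space, a non-ordinary component is an infinite stack of sheets. In the space of Galois representations, these sheets crowd into a bounded piece of a surface, which is fibred over the disc. At a classical point of a sheet, the branch of the other refinement crosses it inside the same surface. A closed condition that holds on the whole stack spreads along the fibres and reaches the crossing branch.

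## 2. Notations and structure

Fix an odd prime $p$, an integer $N$ prime to $p$, and embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\overline{\mathbb Q}_p$. We normalize $v(p)=1$. Rigid spaces are defined over a finite extension of $\mathbb Q_p$, which we enlarge when needed. "Irreducible" for a representation means absolutely irreducible.

Let $G$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $Np\infty$, and let $\varepsilon$ be the cyclotomic character. Dirichlet characters and characters of $\mathbb Z_p^\times$ are viewed as Galois characters through the action on roots of unity. We write $z$ for the identity character of $\mathbb Z_p^\times$ or $\mathbb Q_p^\times$, and $\langle z\rangle$ for the projection $\mathbb Z_p^\times\to1+p\mathbb Z_p$.

The *weight* of a character is the derivative at $1$ of its restriction to $\mathbb Z_p^\times$. Thus $\varepsilon$ has weight $1$, and we normalize Sen weights in the same way. Put $\gamma=\exp(p)$, and let $T=\kappa(\gamma)-1$ be the coordinate on $\mathscr W$.

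A point $x\in X$ has a weight character $\kappa_x$, of weight $k=k_x$, and a slope $\alpha_x=v(a_p(x))>0$. On the semisimple representation $V_x$, geometric Frobenius at $\ell\nmid Np$ has trace $a_\ell(x)$. We have $\det V_x=\varepsilon\kappa_x^{-1}\nu^{-1}$, where $\nu$ is the tame character. A *classical weight* is $z^k\psi$, with $k\ge2$ an integer and $\psi$ of finite order.

We use the halo theorem of Diao and Yao, which builds on [LWX].

**Theorem 2.1** ([DY], [HN]). *There is $r<1$ such that, over the halo $\{|T|>r\}$, the curve $X$ is a disjoint union of pieces that are finite and flat over an annulus. On the $i$-th piece, $\alpha_x=\lambda_i\,v(T)$, and $\lambda_i\to\infty$. Every connected component of $X$ contains infinitely many pieces.*

For the last assertion, a component of finite degree is finite over $\mathscr W$ by [HN, Theorem 1.1], and such a component is ordinary by [DY, §1].

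### 2.1. Structure of the paper

Section 3 compares local conditions at $p$. Section 4 defines the Selmer complexes and records what we need from Kato's work. Section 5 describes the Zariski closure of the eigencurve over a small disc. Theorem 1.1 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7. The table lists the main objects.

| Object | Meaning |
|---|---|
| $X^\circ$ | the complement of a discrete set in $X$, where the triangulation is well behaved |
| $D^+,\ D^-$ | the sub and the quotient in the triangulation of $V_x\otimes\chi$ |
| $x'$ | the other refinement of a classical point $x$, suitably twisted |
| $\mathfrak X^0$ | the space of irreducible odd representations with $0$ as a Sen weight |
| $F_i\times\{\kappa\}$ | finitely many curves containing almost all eigenforms of weight $\kappa$ |

## 3. Local conditions

### 3.1. Triangulations

Let $\mathcal R$ be the Robba ring and $t\in\mathcal R$ Fontaine's element. We write $D(\cdot)$ for the $(\varphi,\Gamma)$-module of a representation and $C(\cdot)$ for the Herr complex. We use the following facts from [Cz, §2] and [Li].

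**(R1)** The nonzero submodules of $\mathcal R(\delta)$ are the modules $t^i\mathcal R(\delta)=\mathcal R(\delta z^i)$ with $i\ge0$. We have $H^0(\mathcal R(\delta))=0$ and $\dim H^1(\mathcal R(\delta))=1$, unless $\delta=z^{-i}$ with $i\ge0$ or $\delta=|z|z^i$ with $i\ge1$. In these exceptional cases, the weight of $\delta$ minus $v(\delta(p))$ is $0$ or $1$.

**(R2)** The module $\mathcal R(\delta)/t$ has no cohomology unless $\delta$ has weight $0$. In that case $H^0$ and $H^1$ are lines and $H^2=0$.

Let $\mu_x$ be the unramified character with $\mu_x(p)=a_p(x)$. By [Ki] and [KPX, §6.4], the Sen weights of $V_x$ are $0$ and $1-k$, and there is a nonzero map $\mathcal R(\mu_x)\to D(V_x)$. In particular $a_p(x)$ is an eigenvalue on $D_{\rm cris}(V_x)$. Hence *a given representation occurs in $X$ with at most two slopes*.

**Definition 3.1.** Let $X^\circ$ be the complement in $X$ of the points where $k\in\mathbb Z_{\ge1}$ and either $\alpha_x\ge k-1$ or $\alpha_x=(k-1)/2$.

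The slope is bounded on an affinoid, so we have removed a discrete set.

**Lemma 3.2.** *If $\alpha_x\ne k-1$, then $V_x|_{G_{\mathbb Q_p}}$ is irreducible. If $x\in X^\circ$, the same holds, and the nonzero map $\mathcal R(\mu_x)\to D(V_x)$ is unique up to a scalar and has saturated image.*

*Proof.* Suppose that $V_x|_{G_{\mathbb Q_p}}$ is reducible. Then $\mathcal R(\mu_x)$ embeds in an étale module $\mathcal R(\delta)$ of weight $0$ or $1-k$. By (R1), $\alpha_x$ is an integer equal to $0$ or $k-1$. This proves the two irreducibility statements.

If the image is not saturated, its saturation is $\mathcal R(\mu_xz^{-i})$ with $i\ge1$. Then $i=k-1$, and $\alpha_x\ge i$ because $D(V_x)$ is étale. So $x\notin X^\circ$.

A second independent map would embed $\mathcal R(\mu_x)$ in the quotient $\mathcal R(\mu_x^{-1}\det V_x)$. By (R1), this forces $k\in\mathbb Z_{\ge1}$ and $2\alpha_x=k-1$. ∎

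Let $x\in X^\circ$, and let $\chi$ be a character of $G$ of weight $m$. Put $W=V_x\otimes\chi$ and $D=D(W)$. We have an exact sequence
$$0\to D^+\to D\to D^-\to0,\qquad D^\pm=\mathcal R(\delta^\pm),\quad \delta^+=\mu_x\chi .$$
The weights of $\delta^+$ and $\delta^-$ are $m$ and $m+1-k$, and $v(\delta^\pm(p))=\pm\alpha_x$.

**Definition 3.3.** The pair $(x,\chi)$ is *regular* if $\alpha_x\notin\{m-1,\ m,\ k-m-1,\ k-m\}$. It is *critical* if $k$ and $m$ are integers with $1\le m\le k-1$.

For a regular pair, (R1) shows that every module $t^iD^\pm$, $i\in\mathbb Z$, has $H^0=0$ and one-dimensional $H^1$. In particular
$$H^1_+:=\ker\big(H^1(D)\to H^1(D^-)\big)=H^1(D^+)$$
is a line.

### 3.2. Removing the triangulation

**Lemma 3.4.** *Let $(x,\chi)$ be regular, and let $j\ge1$ be an integer with $k\notin\{1,\dots,j\}$.*

1. *If $m=j$, then $H^0(t^{-j}D)=0$ and $H^1_+=\ker\big(H^1(D)\to H^1(t^{-j}D)\big)$.*
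2. *If $k-m=j$, then $\dim H^0(D/t^jD)=1$ and $H^1_+=\ker\big(H^1(D)\to H^1(D/t^jD)\big)$.*

*Proof.* (1) Regularity gives $H^0(t^{-j}D)=0$, so the kernel is isomorphic to $H^0(t^{-j}D/D)$.

The graded pieces of $t^{-j}D^-/D^-$ have weights $1-k,\dots,j-k$. None of these is zero, so this module has no cohomology by (R2). The graded pieces of $t^{-j}D^+/D^+$ have weights $0,\dots,j-1$, so its $H^0$ is a line. The kernel is therefore a line contained in the image of $H^1(D^+)$, and it equals $H^1_+$.

(2) The graded pieces of $D^+/t^j$ have the nonzero weights $k-j,\dots,k-1$. Those of $D^-/t^j$ have weights $1-j,\dots,0$. So $D/t^j$ and $D^-/t^j$ have the same cohomology, and $H^0$ is a line.

The boundary map $H^0(D^-/t^j)\to H^1(t^jD^-)$ is an injection between lines, hence an isomorphism. It follows that $H^1(D^-)\to H^1(D^-/t^j)$ is injective, which proves the claim. ∎

A point of $X^\circ$ of classical weight comes from a cuspidal newform, by Coleman's classicality theorem [Co]. We call such a point *classical*.

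**Corollary 3.5.** *If $(x,\chi)$ is regular and critical, then $H^1_+=H^1_f(\mathbb Q_p,W)=H^1_g(\mathbb Q_p,W)$.*

*Proof.* By Lemma 3.4(1) with $j=m$, a class in $H^1_+$ splits after inverting $t$, so it is crystalline. The representation $W$ is de Rham, with exactly one positive weight and no invariants. Hence $H^1_f$ is a line and equals $H^1_+$.

The possible Frobenius slopes on $D_{\rm cris}(W)$ are $\alpha_x-m$ and $k-1-\alpha_x-m$. Neither is $-1$, so $H^1_g=H^1_f$. ∎

### 3.3. Twins

Let $x\in X^\circ$ be classical of weight $z^k\psi$ with $\psi\ne1$, and let $f$ be its newform. By [AL], the newform attached to $f\otimes\psi^{-1}$ has the same level as $f$ and slope $k-1-\alpha_x$. It gives a point $x'\in X^\circ$, the *twin* of $x$, with
$$V_{x'}=V_x\otimes\psi,\qquad \kappa_{x'}=\kappa_x\psi^{-2}.$$
The pairs $(x,\chi)$ and $(x',\chi\psi^{-1})$ have the same representation $W$. They define non-isomorphic submodules $D^+$ and $D'^+$ of $D$, both of weight $m$.

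**Lemma 3.6.** *If $(x,\chi)$ is not critical, then $H^1(D^+)\oplus H^1(D'^+)\to H^1(D)$ is injective.*

*Proof.* The map $D'^+\to D^-$ is nonzero. Comparing weights, its image is $t^{k-1}D^-$. So $D^+\oplus D'^+\to D$ is injective with cokernel $D^-/t^{k-1}$. The graded pieces of the cokernel have weights $m-1,\dots,m-(k-1)$. None is zero, and we conclude by (R2). ∎

## 4. Selmer complexes on the eigencurve

### 4.1. Closed properties

By a *family* we mean a continuous action of $G$ on a projective module of rank two over an affinoid or pseudoaffinoid algebra.

Suppose that such an algebra $R$ is a domain and carries an odd, generically irreducible pseudocharacter of dimension two. Diagonalize complex conjugation over the fraction field. The diagonal matrix entries lie in $R$, as do the products of an upper right entry with a lower left entry. So the upper right entries generate a fractional ideal $\mathfrak b$, and $\mathfrak b\oplus R$ is a stable lattice with continuous action. If $R$ is a Dedekind domain, this is a family. If $R$ is an affinoid of any dimension, we get a family after blowing up $\mathfrak b$.

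**Definition 4.1.** A property of two-dimensional representations of $G$ is *closed* if, in every affinoid family, it holds on a Zariski closed set.

**Lemma 4.2.** *Let a connected smooth rigid curve carry an odd, generically irreducible pseudocharacter. If a closed property holds at infinitely many irreducible points of some affinoid open subset, then it holds at every irreducible point.*

*Proof.* On each connected affinoid open subset we have a family, and the property holds either everywhere or at finitely many points. The first alternative passes from one such subset to any that overlaps it. ∎

For a family $W$, put $K(W)=R\Gamma(G,W)$ and $D=D(W)$. Given a map $D\to Q$, where $Q$ is a $(\varphi,\Gamma)$-module or, in characteristic zero, $Q=D/t^jD$, put
$$K(W,Q)=\operatorname{Cone}\big(K(W)\to C(Q)\big)[-1].$$
These complexes are perfect and commute with derived base change. Over affinoids this is proved in [Po] and [KPX]. Over pseudoaffinoids, see [Bv1] and [Bv2] for the local term, and [Ja, §6] for the global term. Hence the dimensions of the cohomology groups of their fibres are upper semicontinuous.

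At a point where $W$ is irreducible, we have an exact sequence
$$0\to H^0(Q)\to H^1K(W,Q)\to\ker\big(H^1K(W)\to H^1(Q)\big)\to0.\tag{4.1}$$

**Definition 4.3.** For $x\in X^\circ$, put $h(x,\chi)=\dim H^1K(V_x\otimes\chi,D^-)$. We also define the following closed properties of a representation $W$:

- $P_j^+$ holds if $H^1K(W,t^{-j}D)\ne0$;
- $P_j^-$ holds if $\dim H^1K(W,D/t^jD)\ge2$;
- $W$ is *degenerate* if $\dim H^1K(W)\ge2$ or $H^1K(W,D)\ne0$.

We impose no condition at the primes dividing $N$. So $h=0$ implies that the Selmer group with unramified conditions there vanishes too.

**Lemma 4.4.**

1. *In case (1) of Lemma 3.4, $h(x,\chi)\ne0$ if and only if $W$ satisfies $P_j^+$. In case (2), the same holds with $P_j^-$.*
2. *Let $x$ be classical with twin $x'$. Suppose that $(x,\chi)$ and $(x',\chi\psi^{-1})$ are regular and not critical, and that $h\neq0$ at both. Then $V_x\otimes\chi$ is degenerate.*

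*Proof.* Part (1) follows from Lemma 3.4 and (4.1). For (2), we may assume that $H^1K(W)$ is a line. By (4.1), its image in $H^1(D)$ lies in both $H^1(D^+)$ and $H^1(D'^+)$. The image is therefore zero by Lemma 3.6, and $H^1K(W,D)\ne0$. ∎

### 4.2. The jump locus up to the boundary

The eigencurve, together with its pseudocharacter and $a_p$, extends to a pseudorigid curve over the boundary of weight space [AIP], [JN1]. By a *chart* we mean a connected affinoid or pseudoaffinoid open subset $\operatorname{Spa}R$ of the normalization [JN2] of a non-ordinary component of this curve. Then $R$ is a Dedekind domain, and its characteristic zero locus is open in $X$.

**Proposition 4.5.** *Let $R$ be a chart, $A$ an affinoid or pseudoaffinoid $R$-algebra, and $\chi:G\to A^\times$ a continuous character. There is an ideal $J\subset A$ such that a point of $A$ lying over $x\in X^\circ$ kills $J$ if and only if $h(x,\chi)\ne0$.*

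*Proof.* Choose a family $V$ over $R$ as in §4.1. Put $\delta=\mu^{-1}\det V$, where $\mu$ is unramified with $\mu(p)=a_p$.

The module $\mathcal L=\operatorname{Hom}(D(V),\mathcal R(\delta))$ is the $H^0$ of a complex of finite projective $R$-modules in degrees $0,1,2$, which commutes with base change. At every point of $X^\circ$, the $H^0$ of the fibre of this complex is a line, by Lemma 3.2. Since $R$ is a Dedekind domain, $\mathcal L$ is a direct summand of rank one of the degree zero term.

The tautological map $D(V)\to\mathcal R(\delta)\otimes\mathcal L^{-1}$ is therefore nonzero in every fibre. Over $X^\circ$ it is the quotient map of the triangulation. Now apply upper semicontinuity to $K(V\otimes\chi,\mathcal R(\delta\chi)\otimes\mathcal L^{-1})$ over $A$. ∎

### 4.3. Consequences of Kato's theorems

**Proposition 4.6.** *Let $x\in X^\circ$ be classical.*

1. *Suppose that $(x,\chi)$ is regular and critical. If $2m=k$, then $h(x,\chi)=\dim H^1_f(\mathbb Q,W)$. If $|2m-k|>2$, then $h(x,\chi)=0$.*
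2. *Among the characters $\chi$ with a given prime-to-$p$ part, only finitely many make $V_x\otimes\chi$ degenerate.*

*Proof.* (1) For $\ell\mid N$, purity shows in both cases that neither $W$ nor $W^\vee(1)$ has $G_{\mathbb Q_\ell}$-invariants. So $H^1(\mathbb Q_\ell,W)=0$. By Corollary 3.5 and (4.1), $h(x,\chi)=\dim H^1_f(\mathbb Q,W)$. This group vanishes at non-central critical twists by [Ka, Theorem 14.2].

(2) Absorb the prime-to-$p$ part of $\chi$ into the newform. By [Ka, Theorem 12.4], the global Iwasawa cohomology has rank one in degree $1$ and is torsion in degree $2$. By [Ka, Theorem 12.5(1)] and the nonvanishing of critical twisted $L$-values, the zeta element has non-torsion image in local Iwasawa cohomology, on each component of the Iwasawa algebra.

Hence, for all but finitely many $\chi$, the group $H^1(G,W)$ is a line that injects into $H^1(\mathbb Q_p,W)$. Also $H^0(\mathbb Q_p,W)=0$ by Lemma 3.2. Such a $W$ is not degenerate. ∎

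## 5. Curves of constant Sen weights

Let $\mathfrak X$ be the rigid space of odd two-dimensional pseudocharacters of $G$ [Ch]. It is the disjoint union of the generic fibres of the Noetherian pseudodeformation rings $R_{\bar\rho}$. The determinant gives a map $\mathfrak X\to\mathscr W$ compatible with the weight map of $X$. In the irreducible locus, let $\mathfrak X^0$ be the closed subspace where the constant term of the Sen polynomial vanishes.

### 5.1. Boundedness and tangent spaces

The next lemma follows the argument of [Pa].

**Lemma 5.1.** *For an affinoid $\Omega\subset\mathscr W$, the part of $X$ over $\Omega$ maps into an affinoid open subset of $\mathfrak X$.*

*Proof.* Fix $e$ large. For $\kappa\in\Omega$, let $\mathcal D_\kappa^\circ$ be the unit ball in the dual of the functions on $\mathbb Z_p$ that are analytic on discs of radius $p^{-e}$. Give it the usual Iwahori action of weight $\kappa z^{-2}$. Every $x\in X$ of weight $\kappa$ is the system of eigenvalues of a modular symbol $\Phi$ with values in $\mathcal D^\circ_\kappa$ [Be2, Chapter 7]. We scale $\Phi$ to be primitive.

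A matrix acts on functions by a Möbius substitution, followed by multiplication by $\kappa z^{-2}$ evaluated on a linear form. So there is an $n$, independent of $\kappa\in\Omega$, such that matrices congruent to $1$ modulo $p^n$ act trivially on $\mathcal D_\kappa^\circ/p$.

Let $Y_n$ be the adelic modular curve with tame level $\Gamma_1(N)$ and full level $p^n$. Then $\Phi\bmod p$ lies in $H^1_c(Y_n,\mathbb F_p)\otimes\mathcal D_\kappa^\circ/p$, where the Hecke operators away from $Np$ act on the first factor. That factor is a fixed finite group. Since $\Phi$ is primitive, the eigenvalues $a_\ell(x)$ generate a subring of $\overline{\mathbb Z}_p/p$ of bounded cardinality.

So only finitely many residual pseudocharacters occur. Traces of Frobenius topologically generate each $R_{\bar\rho}$ over its Witt vectors. Hence there is a $d$, independent of $x$, such that $|g(x)|^d\le|p|$ for all $g$ in the maximal ideal of $R_{\bar\rho}$. These inequalities define an affinoid. ∎

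**Lemma 5.2.** *If $x\in X^\circ$ is classical, the tangent space of $\mathfrak X^0$ at $V_x$ has dimension at most $2$.*

*Proof.* The tangent space of $\mathfrak X$ is $H^1(G,\operatorname{ad}V_x)$. A CM form of finite slope has slope $0$, $(k-1)/2$ or $k-1$, so $x$ is not CM. By the theorem of Newton and Thorne for non-CM newforms [NT1], $H^1_f(\mathbb Q,\operatorname{ad}V_x)=0$.

For $\ell\mid N$, the local component of the newform is generic, so $H^0(\mathbb Q_\ell,\operatorname{ad}V_x(1))=0$ and $H^1=H^1_f$ at $\ell$. At $p$, local irreducibility and the determinant give $H^0(\mathbb Q_p,\operatorname{ad}V_x(1))=0$. So $H^1/H^1_f$ has dimension $4-1=3$ at $p$. Thus $\dim H^1(G,\operatorname{ad}V_x)\le3$.

An infinitesimal twist changes the Sen weights to $\epsilon$ and $1-k+\epsilon$. It changes their product by $(1-k)\epsilon\ne0$. So the equation of $\mathfrak X^0$ has nonzero differential. ∎

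### 5.2. The closure of the sheets

A *classical disc* is a disc $\Omega=\{\kappa_1\langle z\rangle^u:|u|\le p^{-e}\}$ contained in the halo, with $\kappa_1$ classical and $e\ge0$. It contains classical weights with $k$ arbitrarily large. We take the halo thin enough that all classical weights in it have $\psi\neq1$.

A *sheet* over $\Omega$ is a connected component of the part of $X$ over $\Omega$. By Theorem 2.1, a sheet is finite and surjective over $\Omega$ and has constant slope. Only finitely many sheets have slope below a given bound. In particular, every sheet contains infinitely many classical points of $X^\circ$.

**Proposition 5.3.** *Every classical disc $\Omega$ contains a classical disc $\Omega'$ with the following property. There are smooth, geometrically connected affinoid curves $F_1,\dots,F_l$ and maps $\iota_i:F_i\times\Omega'\to\mathfrak X$ over $\mathscr W$ such that:*

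1. *for all but finitely many sheets over $\Omega'$, the map to $\mathfrak X$ factors through some $\iota_i$, and we then say that the sheet belongs to $F_i$;*
2. *if $x\in X^\circ$ is a classical point on a sheet belonging to $F_i$, then the image of $\iota_i$ contains a neighbourhood of $V_x$ in $\mathfrak X^0$.*

*Proof.* By Lemma 5.1, all sheets over $\Omega$ map into one affinoid open subset of $\mathfrak X$ lying over $\Omega$. Take the Zariski closure of their images. It has finitely many irreducible components, each of which is the closure of the sheets that it contains.

A closed subset of dimension one contains only finitely many sheets. Indeed, its components that are not vertical have finitely many points of a given weight, and each such point accounts for at most two slopes.

Now let $Y$ be a component of dimension at least $2$, with normalization $\widetilde Y$. By §4.1 there is a family on a blow-up of $\widetilde Y$. Functions on the blow-up descend to $\widetilde Y$, so the constant term of the Sen polynomial is a function on $\widetilde Y$. It vanishes on a Zariski dense set. Hence the irreducible locus of $Y$ lies in $\mathfrak X^0$.

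Let $x\in X^\circ$ be a classical point on a sheet in $Y$. The local ring of $\mathfrak X^0$ at $V_x$ has embedding dimension at most $2$ by Lemma 5.2, and it surjects onto that of $Y$. So $Y$ has dimension exactly $2$, is smooth at $V_x$, and coincides with $\mathfrak X^0$ near $V_x$.

Only finitely many sheets lie in the non-normal locus of $Y$. The other sheets in $Y$ lift to $\widetilde Y$, because they are normal.

The locus where $\widetilde Y\to\Omega$ is not smooth is Zariski closed of dimension at most one. As $\widetilde Y$ has finitely many singular points, $d\kappa$ vanishes generically on each curve in this locus. So $\kappa$ is constant on each such curve, and the map is smooth outside finitely many fibres. Choose a classical weight $\kappa_2\in\Omega$ that avoids these fibres for every $Y$.

Kiehl's tubular neighbourhood theorem [Kie, Theorem 1.18] states that, if a function $g$ on a smooth affinoid cuts out a smooth hypersurface $F$, then a sufficiently thin tube $\{|g|\le\eta\}$ is isomorphic to the product of $F$ with a disc, with $g$ as the second coordinate. So over a small classical disc $\Omega'$ around $\kappa_2$, each $\widetilde Y$ is the product of its fibre at $\kappa_2$ with $\Omega'$.

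Let the $F_i$ be the geometric connected components of these fibres. Part (1) follows because sheets are connected. Part (2) follows because $\widetilde Y=Y=\mathfrak X^0$ near $V_x$. ∎

**Corollary 5.4.** *Fix $\kappa\in\Omega'$ and a character $\chi$. Suppose that a closed property holds for $V_y\otimes\chi$, where $y$ runs over points of weight $\kappa$ and unbounded slope on sheets belonging to $F_i$. Then it holds for $V\otimes\chi$ for every irreducible $V$ in the image of $F_i\times\{\kappa\}$.*

*Proof.* The representations $V_y$ are irreducible once the slope is large, by Lemma 3.2. Each occurs with at most two slopes, so they give infinitely many points of the connected affinoid curve $F_i\times\{\kappa\}$. Apply Lemma 4.2. ∎

## 6. Special curves

Let $Z$ be a special curve with data $(\kappa_0,\chi_0,a,b)$ and direction $s=b/a$. The map $\tau\mapsto\kappa_0\tau^a$ is finite étale onto a component of $\mathscr W$. So $Z$ is a smooth curve, finite étale over a component of $X$. Write $Z^\circ$ for its part over $X^\circ$.

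**Lemma 6.1.** *If $\kappa_0\tau^a$ lies in the halo, then $Z$ has points of unbounded slope over $\tau$.*

*Proof.* The preimage of the halo in $\mathscr T$ is the complement of finitely many closed discs, so it is connected. By Theorem 2.1, $Z$ has infinitely many connected pieces over it, with $\lambda_i\to\infty$. Each piece is finite and flat, hence surjective. ∎

### 6.1. Passing to the twin

Let $\tau_1\in\mathscr T$ have large finite order. The disc $\{\tau_1\langle z\rangle^u:|u|\le1\}$ maps isomorphically onto a classical disc $\Omega$. On it, $\chi$ is a function $\chi(\kappa)$ of $\kappa$, and
$$m=m_0+s(k-k_0).\tag{6.1}$$
At a classical weight we have $u\in\mathbb Z_p$, so $m\in\mathbb Z_p$.

Apply Proposition 5.3 to $\Omega$. By Lemma 6.1, $Z$ contains infinitely many sheets over $\Omega'$. So there is an infinite set $\mathcal S$ of them that belong to a single curve $F=F_i$.

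Let $x\in X^\circ$ be a classical point of weight $z^k\psi$ on a sheet in $\mathcal S$, and let $x'$ be its twin. The map $y'\mapsto V_{y'}\otimes\psi^{-1}$ sends a neighbourhood of $x'$ into $\mathfrak X^0$, and it sends $x'$ to $V_x$. By Proposition 5.3(2),
$$V_{y'}\otimes\psi^{-1}\ \text{ lies in the image of }\ F\times\{\kappa_{y'}\psi^2\}\quad\text{for all $y'$ near $x'$.}\tag{6.2}$$

Call $Z$ *degenerate* if $V_y\otimes\chi$ is degenerate at every point of $Z$ where $V_y$ is irreducible.

**Proposition 6.2.** *Suppose that $s\notin\mathbb Q\cap[0,1]$ and that $h\ne0$ on all of $Z^\circ$. Then $Z$ is degenerate.*

*Proof.* Fix a sheet in $\mathcal S$, and let $x$ be a classical point on it with $k_x$ large. Write $\chi_x=\chi(\kappa_x)$, of weight $m_x$. By (6.1), either $m_x\notin\mathbb Q$, or $m_x<0$, or $m_x>k_x$. The slopes of $x$ and $x'$ lie in $(0,k_x-1)$. So $(x,\chi_x)$ and $(x',\chi_x\psi^{-1})$ are regular and not critical. We will show that $h(x',\chi_x\psi^{-1})\ne0$.

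We first choose test weights $\kappa_j\to\kappa_x$, indexed by positive integers $j\to\infty$. Write $k_j$ for the weight of $\kappa_j$.

- If $s\notin\mathbb Q$ or $s<0$, let $j$ converge $p$-adically to $m_x$. Let $\kappa_j$ be the point of $\Omega'$ at which $m=j$. Then $k_j=k_0+(j-m_0)/s$. Put $P_j=P_j^+$.
- If $s\in\mathbb Q$ and $s>1$, let $j$ converge $p$-adically to $k_x-m_x$. Let $\kappa_j$ be the point at which $k-m=j$. Then $k_j=k_0+(j-k_0+m_0)/(1-s)$. Put $P_j=P_j^-$.

In both cases $k_j$ is irrational or negative for large $j$. So every point of $X$ whose weight character has weight $k_j$ lies in $X^\circ$, and $k_j\notin\{1,\dots,j\}$.

Fix a large $j$. The points $y$ of weight $\kappa_j$ on the sheets in $\mathcal S$ satisfy $h(y,\chi(\kappa_j))\ne0$. All but finitely many of these pairs are regular. By Lemma 4.4(1), the corresponding representations $V_y\otimes\chi(\kappa_j)$ satisfy $P_j$. By Corollary 5.4, so does $V\otimes\chi(\kappa_j)$ for every irreducible $V$ in the image of $F\times\{\kappa_j\}$.

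The weight map is locally finite and flat, so there are points $y'_j\to x'$ of weight $\kappa_j\psi^{-2}$. By (6.2), $V_{y_j'}\otimes\chi(\kappa_j)\psi^{-1}$ satisfies $P_j$. For large $j$, the slope of $y_j'$ equals that of $x'$, so the pair $(y_j',\chi(\kappa_j)\psi^{-1})$ is regular. Lemma 4.4(1) now gives
$$h\big(y'_j,\chi(\kappa_j)\psi^{-1}\big)\ne0 .$$
Letting $j\to\infty$ and using Proposition 4.5, we obtain $h(x',\chi_x\psi^{-1})\ne0$.

By Lemma 4.4(2), $V_x\otimes\chi_x$ is degenerate. This holds for infinitely many $x$ on one sheet, so $Z$ is degenerate by Lemma 4.2. ∎

### 6.2. Degenerate curves are central

**Proposition 6.3.** *A special curve of direction $s\ne1/2$ is not degenerate.*

*Proof.* We first fix finitely many reference forms. In each component of $\mathscr W$, choose a classical disc and apply Proposition 5.3. Call the resulting curves $F_i^*$, and discard those to which no sheet belongs. Choose a classical weight $\kappa_*$ in the smaller disc, with $k$ so large that the image of each $F^*_i\times\{\kappa_*\}$ contains $V_g$ for some classical point $g\in X^\circ$. Let $\mathcal G$ be the finite set of these points $g$.

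Suppose that $Z$ is degenerate. Take $\tau_1$, $x$, $x'$ and $\psi$ as in §6.1. Let $Z'$ be the special curve with data
$$(\kappa_0\psi^{-2},\ \chi_0\psi^{-1},\ a,\ b)$$
that passes through $x'$, at the same value of $\tau$ as $x$.

Apply Corollary 5.4 to the property of being degenerate, at each weight in $\Omega'$. Together with (6.2), it shows that the points of $Z'$ near $x'$ give degenerate representations. So $Z'$ is degenerate, by Lemma 4.2.

Now move along $Z'$ to the reference weight in its component of $\mathscr W$. Choose $\tau$ with $\kappa_0\psi^{-2}\tau^a=\kappa_*$, and put $\chi'=\chi_0\psi^{-1}\tau^b$. By Lemma 6.1, $Z'$ has points of unbounded slope over $\tau$. Infinitely many of them lie on sheets belonging to a single $F_i^*$. By Corollary 5.4,
$$V_g\otimes\chi'\ \text{ is degenerate for some }g\in\mathcal G.$$
On $1+p\mathbb Z_p$ we have
$$\chi'^{\,a}=\chi_0^a\,(\kappa_*/\kappa_0)^b\,\psi^{2b-a}.$$

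Let the order of $\tau_1$ tend to infinity. Then so does the order of $\psi$. Since $2b\ne a$, we obtain infinitely many characters $\chi'$, all with the same prime-to-$p$ part. As $\mathcal G$ is finite, this contradicts Proposition 4.6(2). ∎

### 6.3. Proof of Theorem 1.1

Suppose that the set where $h\ne0$ is not discrete in $Z$. By Proposition 4.5 and the connectedness of $Z$, it is all of $Z^\circ$. If $s\notin\mathbb Q\cap[0,1]$, Propositions 6.2 and 6.3 give a contradiction.

Suppose instead that $s\in\mathbb Q\cap[0,1]$ and $s\ne1/2$. Take a sheet in $\mathcal S$ of slope greater than $k_0$. On it, take a classical point with $k-k_0$ large and divisible by the denominator of $s$. By (6.1), the pair $(x,\chi)$ is critical and $|2m-k|>2$.

Each of $m$ and $k-m$ is either a constant less than $k_0$, or tends to infinity with $k$. So the pair is regular. Then $h(x,\chi)=0$ by Proposition 4.6(1), which is again a contradiction. ∎

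## 7. An application to highly ramified newforms

### 7.1. Torsion points near the boundary

The following lemma is a pseudorigid version, for curves, of the formal Manin–Mumford theorem of [Se], which extends rigidity results of Chai and Hida.

**Lemma 7.1.** *Let $B$ be a pseudoaffinoid domain of dimension one with $p\ne0$. Let $T\in B$ be a topologically nilpotent unit, and let $q,q'\in B$ be such that $q-1$ and $q'-1$ are topologically nilpotent. Let $y_i$ be distinct characteristic zero points at which $\zeta_i=q(y_i)$ and $\zeta_i'=q'(y_i)$ are $p$-power roots of unity. Suppose that*
$$v(T(y_i))=v(\zeta_i-1)\to0,\qquad \operatorname{ord}\zeta_i'\le p^c\operatorname{ord}\zeta_i .$$
*Then $q'^{\,a}=\zeta q^b$ for a root of unity $\zeta$ and some $a,b\in\mathbb Z_p$, not both divisible by $p$, with $a\ne0$.*

*Proof.* Take all limits along a non-principal ultrafilter. Put
$$\mathfrak p=\{g\in B:\lim v(g(y_i))>0\},\qquad \mathfrak p'=\Big\{g\in B:\lim \frac{v(g(y_i))}{v(T(y_i))}=\infty\Big\}.$$
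For each $g\in B$, some $T^eg$ is power-bounded. It follows that $\mathfrak p\subset\mathfrak p'$ are prime ideals. They contain $p$, and $B$ is a domain of dimension one. Hence $\mathfrak p=\mathfrak p'$.

Choose $a_i,b_i\in\mathbb Z_p$, not both divisible by $p$, with $\zeta_i'^{\,a_i}=\zeta_i^{b_i}$. Let $(a,b)$ be the limit of $(a_i,b_i)$, and put $g=q'^{\,a}q^{-b}$. Then
$$g(y_i)=\zeta_i'^{\,a-a_i}\zeta_i^{\,b_i-b}$$
is a root of unity whose order, divided by that of $\zeta_i$, tends to zero. So $g-1\in\mathfrak p'=\mathfrak p$.

Therefore the order of $g(y_i)$ is bounded for infinitely many $i$. So $g$ takes one value $\zeta$ at infinitely many points, and $g=\zeta$. Finally, $a\ne0$ because $q$ is not constant. ∎

### 7.2. Proof of Theorem 1.2

Suppose that the theorem fails. Then there are pairs $(f_i,\xi_i)$ as in the statement, with nonzero Selmer group, such that the conductor of the nebentypus of $f_i\otimes\xi_i$ tends to infinity. The levels $Np^{n_i}$ tend to infinity as well.

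Let $x_i\in X$ be a point attached to $f_i$, of weight $z^k\psi_i$, and put $\chi_i=\varepsilon^{k/2}\xi_i^{-1}$. Then $V_{x_i}\otimes\chi_i=V_{f_i\otimes\xi_i}(k/2)$. The slopes are positive and tend to $0$. So for large $i$ we have $x_i\in X^\circ$, and $(x_i,\chi_i)$ is regular. By Proposition 4.6(1), $h(x_i,\chi_i)\ne0$.

For large $i$ we have $v(T(x_i))=1/\big((p-1)p^{n_i-2}\big)$. So the points $x_i$ lie in the region
$$|p|\le|T|\ne0,\qquad |T|^M\le|a_p|$$
of the extended eigencurve. This region is quasi-compact, since it is finite over a bounded part of the spectral curve. After passing to a subsequence, all the $x_i$ lie in one chart $R$, in which $T$ is a topologically nilpotent unit. We may also assume that the $\chi_i$ differ from one another only by characters of $1+p\mathbb Z_p$.

Let $A$ be the two-dimensional pseudoaffinoid algebra of the disc
$$|\chi(\gamma)-1|^{p^c}\le|T|$$
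over $R$. This is one of the Banach stages of the distribution algebra in [Ja]. The points $y_i=(x_i,\chi_i)$ lie in $\operatorname{Spa}A$ and kill the ideal $J$ of Proposition 4.5. After passing to a subsequence again, they lie on one irreducible component $\operatorname{Spa}B$ of the zero locus of $J$.

If $\dim B=2$, then $h\ne0$ on a neighbourhood of $y_1$. This contradicts Theorem 1.1 for the special curve of direction $0$ through $y_1$. So $\dim B=1$.

Apply Lemma 7.1 with $q=\kappa(\gamma)\gamma^{-k}$ and $q'=\chi(\gamma)\gamma^{-k/2}$. We get a relation $q'^{\,a}=\zeta q^b$ on $B$. It says that, near $y_1$, the curve $\operatorname{Spa}B$ lies in the special curve with data $(\kappa_{x_1},\chi_1,a,b)$. On that special curve, the set where $h\ne0$ is therefore not discrete.

Theorem 1.1 gives $a=2b$, so $b$ is a unit. Then $q/q'^{\,2}$ is constant on $B$. But its value at $y_i$ is the value at $\gamma$ of the $p$-part of $\psi_i\xi_i^2$, whose order tends to infinity. This contradiction proves the vanishing of the Selmer group.

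For $k=2$, the rational points of the abelian variety, tensored with $\mathbb Q$, form a vector space over the Hecke field. A $p$-adic completion of this space injects into the Selmer group. So the space is zero. ∎

### 7.3. Proof of Theorem 1.3

Sections 4, 6 and 7.2 used only three facts about $K(W)$:

- it is a perfect complex that maps to $C(D(W))$ and commutes with base change;
- its $H^0$ vanishes at irreducible points;
- it satisfies Proposition 4.6.

We run the same argument with a complex built from the zeta element.

Let $\bar\rho$ satisfy the conditions of Theorem 1.3, which are stable under twisting. Let $\rho^u$ be the universal deformation of $\bar\rho$ as a representation of $G$. Nakamura [Na, Theorem 1.1] constructs a linear map
$$\mathbf z:(\rho^u)^\vee\to H^1_{\rm Iw}\big(\mathbb Z[1/Np],(\rho^u)^\vee(1)\big).$$
Its specialization at any newform is Kato's zeta morphism, multiplied by the Euler polynomials at the primes dividing $N$.

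Along a special curve $Z$, or on the algebra $A$ of §7.2, write
$$W=\rho^\vee(1)\otimes\theta .$$
Here $\rho$ is the twist of $V_x$ by a fixed Dirichlet character, and $\theta$ is a character of $\mathbb Z_p^\times$. Apply $\mathbf z$ to a basis vector of the eigenspace of complex conjugation that matches the parity of $\theta$. Specializing gives a class $\mathbf z_W\in H^1(G,W)$.

Let $K^{\mathbf z}(W)$ be the coefficient ring placed in degree $1$, mapping to $C(D(W))$ by the localization of $\mathbf z_W$. Define $h^{\mathbf z}$, the properties $P_j^\pm$ and degeneracy using $K^{\mathbf z}$ in place of $K$.

When we pass to a twin, we absorb $\psi^{-1}$ into the Dirichlet character that defines $\rho$. Then $\rho$ and $\theta$ are unchanged at the crossing point. Every family that occurs is thus pulled back from the same universal pair $(\rho^u,\theta)$, and the first two facts hold. It remains to check the two parts of Proposition 4.6.

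*Part (1).* Let $(x,\chi)$ be regular and critical, with $2m=k$ or $|2m-k|>2$. By Corollary 3.5, $h^{\mathbf z}(x,\chi)\ne0$ if and only if the dual exponential of $\mathbf z_W$ vanishes. By Kato's reciprocity law [Ka, Theorem 12.5(1)], this happens exactly when $L(W^\vee(1),0)$, with the Euler factors at $Np$ removed, is zero.

The removed factors are nonzero by purity. The functional equation then gives
$$h^{\mathbf z}(x,\chi)\ne0\iff L(W,0)=0.\tag{7.1}$$
If $|2m-k|>2$, this $L$-value is nonzero, by the Euler product and the functional equation.

*Part (2).* Fix a newform $g$, and let $\psi$ have $p$-power conductor. Twisting identifies the Iwasawa cohomology of $g\otimes\psi$ with that of $g$. The reciprocity law expresses both zeta elements through the same $L$-values. So they agree, up to a nonzero constant, on each component of the Iwasawa algebra.

Hence the degeneracy of a twist of $V_g$ does not depend on which character $\psi$ has been absorbed into $\rho$. The zeta element of $g$ has non-torsion localization at $p$, and the Euler polynomials are not zero divisors. So only finitely many twists with a given prime-to-$p$ part are degenerate.

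Theorem 1.1 therefore holds for $h^{\mathbf z}$ on every special curve whose residual representation satisfies the hypotheses. Suppose now that there is a sequence $(f_i,\xi_i)$ as in §7.2, satisfying these hypotheses, with $L(f_i\otimes\xi_i,k/2)=0$. By (7.1), $h^{\mathbf z}(x_i,\chi_i)\ne0$. The argument of §7.2 then gives a contradiction. ∎
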